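\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amssymb,hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\oo}{\mathcal{O}}
\newcommand{\xx}{\mathcal{X}}
\newcommand{\vv}{\mathcal{V}}
\newcommand{\eee}{\mathcal{E}}
\newcommand{\db}{\bar{\partial}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Rigidity of holomorphic Lefschetz numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the holomorphic Lefschetz numbers of a compact complex manifold are constant along the flow of any holomorphic vector field, whatever its zeros. This settles the degenerate case left open by Lusztig in 1969. The elliptic genera of level $N$ are rigid in the same generality, whereas the Atiyah-Hirzebruch vanishing theorem fails.
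\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a compact connected complex manifold, let $g$ be an automorphism of $X$, and let $V$ be a holomorphic vector bundle to which $g$ is lifted. The associated holomorphic Lefschetz number is
\[
\chi(g,V)=\sum_k(-1)^k\tr\bigl(g^*\mid \mathrm{H}^k(X,V)\bigr).
\]
One of the earliest applications of the Atiyah-Bott fixed point formula \cite{AB} is the following rigidity statement:

\begin{theorem}\cite{Lu1}, \cite{Ko}\label{LK}
Let $v$ be a holomorphic vector field on $X$ with flow $\phi_t$. Assume that $v$ generates a circle action, or that its zeros are isolated and nondegenerate. Then the numbers $\chi(\phi_t,\Omega^p_X)$ do not depend on $t$.
\end{theorem}

If $X$ is K\"ahler, this follows from Hodge theory, since the identity component $\Aut^0(X)$ of the automorphism group then acts trivially on Dolbeault cohomology. On other manifolds the theorem expresses a cancellation between different degrees. For instance, the holomorphic one-forms on a compact quotient $\mathrm{SL}_2(\C)/\Gamma$ carry the coadjoint representation of $\mathrm{SL}_2(\C)$.

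\medskip

Theorem \ref{LK} is proved by letting $t$ go to infinity in the fixed point formula, and this argument has had many successors. Atiyah and Hirzebruch \cite{AH} used it to show that the $\hat A$-genus of a connected closed spin manifold with a nontrivial circle action is zero, and Hattori \cite{Ha} treated the other fractional powers of the canonical bundle. In the eighties, Witten \cite{W} predicted infinite series of rigid operators. His conjecture was proved by Taubes \cite{T} and Bott-Taubes \cite{BT}, the complex versions are due to Hirzebruch \cite{Hi} and Krichever \cite{Kr}, and Liu \cite{Li2} found a short proof based on modular invariance. With
\[
\sum_{l\geq 0}q^l\,\eee_l(y)=\bigotimes_{k\geq 1}\Bigl(\Lambda_{-yq^{k-1}}\Omega^1_X\otimes\Lambda_{-y^{-1}q^k}\mathrm{T}_X\otimes \mathrm{S}_{q^k}\Omega^1_X\otimes \mathrm{S}_{q^k}\mathrm{T}_X\Bigr),
\]
the rigidity of the elliptic genus of level $N$ reads:

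\begin{theorem}\cite{Hi}\label{WH}
Assume that $\mathrm{c}_1(X)$ is divisible by $N$ in $\mathrm{H}^2(X,\Z)$, and let $y\neq 1$ be an $N$-th root of unity. Then the functions $g\mapsto\chi(g,\eee_l(y))$ are constant on every circle subgroup of $\Aut(X)$.
\end{theorem}

All these proofs need a smooth fixed locus on whose normal bundle the linearized field is invertible. For a general holomorphic vector field, the zero set is singular and the linear part has nilpotent blocks. On a non-K\"ahler manifold there is also no Jordan decomposition that would reduce the problem to a compact group. Chern numbers can still be localized at degenerate zeros \cite{CL}, and O'Brian \cite{O} wrote the contribution of an isolated degenerate zero to the Lefschetz number as a Grothendieck residue. As for rigidity, Lusztig reports in \cite[item 9]{Lu2} that he tried without success to understand the case of degenerate vector fields, and to our knowledge the question has remained open.

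\medskip

Our main result removes every assumption on the vector field:

\begin{theorem}\label{main}
For any compact connected complex manifold $X$ and any integer $p$, the function $g\mapsto\chi(g,\Omega^p_X)$ is constant on $\Aut^0(X)$.
\end{theorem}

Equivalently, each nontrivial irreducible representation of $\Aut^0(X)$ occurs equally often among the composition factors of $\mathrm{H}^{\mathrm{even}}(X,\Omega^p_X)$ and of $\mathrm{H}^{\mathrm{odd}}(X,\Omega^p_X)$. Theorem \ref{WH} extends in the same way:

\begin{theorem}\label{elliptic}
Assume that $\mathrm{c}_1(X)$ is divisible by $N$ in $\mathrm{H}^2(X,\Z)$, and let $y\neq1$ be an $N$-th root of unity. Then the functions $g\mapsto\chi(g,\eee_l(y))$ are constant on $\Aut^0(X)$. If $\mathrm{c}_1(X)$ is a torsion class, this holds for every $y$ in $\C^*$.
\end{theorem}

The vanishing theorems behave differently. They hold when no zero has nilpotent linear part, and they can fail otherwise:

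\begin{theorem}\label{vanishing}
\emph{(i)} Let $M$ be a holomorphic line bundle such that $M^N\simeq K_X$. If $X$ carries a holomorphic vector field having no zero with nilpotent linear part, then $\chi(X,M^j)=0$ for $0<j<N$.

\emph{(ii)} There are compact connected complex spin fourfolds $X$ with $\hat A(X)=-8$ and $\dim\Aut(X)$ arbitrarily large.
\end{theorem}

By \cite{AH}, the manifolds in (ii) have no nontrivial smooth circle action.

\medskip

The proofs do not compute any residue. The equivariant Chern classes of a vector field lie in a finite-dimensional algebra, so that its characteristic numbers define a distribution with finite support. A character of the flow is a combination of exponentials with constant coefficients, and this eliminates all the terms of the distribution except those of one specific order at each point. The remaining formula has the same shape as the fixed point formula of a circle action.

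\medskip

The plan is the following. In \S\ref{equiv}, we recall the holomorphic equivariant cohomology of Bott \cite{B}, Carrell-Lieberman \cite{CL} and Liu \cite{Li1}, and we construct the distribution (Proposition \ref{finite}). In \S\ref{char}, we compute the character of a flow from the Riemann-Roch theorem in Hodge cohomology, and we deduce the fixed point formula (Proposition \ref{fixed}). Theorems \ref{main}, \ref{elliptic} and \ref{vanishing} are proved in \S\ref{pf}.

\section{Holomorphic equivariant cohomology}\label{equiv}

We fix a compact connected complex manifold $X$ of dimension $n$ and a holomorphic vector field $v$ on $X$, with zero set $Z$ and flow $(\phi_t)_{t\in\C}$. Let $L$ be the Lie derivative along $v$ on $\Omega^1_X$. In a local holomorphic frame, $L=v+A$ where $A$ is a holomorphic matrix. At a point $z$ of $Z$, the matrix $A(z)$ represents the transpose of the linear part of $v$.

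\begin{definition}
The spectrum of $v$ is the set $\Sigma$ of all $\lambda=(\lambda_1,\dots,\lambda_n)$ in $\C^n$ that list, in some order, the eigenvalues of $A(z)$ for some $z$ in $Z$. We denote by $d(\lambda)$ the number of indices $a$ such that $\lambda_a=0$.
\end{definition}

The coefficients of the characteristic polynomial of $A(z)$ are holomorphic functions on the compact analytic set $Z$. Hence $\Sigma$ is finite.

\medskip

Let $\mathcal{A}^{p,q}$ be the sheaf of smooth $(p,q)$-forms on $X$, and put
\[
\mathcal{A}^k=\bigoplus_{q-p=k}\mathcal{A}^{p,q},\qquad \db_v=\db-\iota_v.
\]
Since $v$ is holomorphic, $\db_v$ is an odd derivation of degree one and of square zero. The cohomology of $(\mathcal{A}^\bullet(X),\db_v)$ in degree zero is a commutative algebra, denoted by $\mathrm{H}_v$. By Stokes' formula, integration of the $(n,n)$-component defines a linear form on $\mathrm{H}_v$.

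\begin{lemma}\label{nilpotent}
The algebra $\mathrm{H}_v$ is finite-dimensional. If $\alpha$ is a closed element of $\mathcal{A}^0(X)$ whose $(0,0)$-component vanishes on $Z$, then the class of $\alpha$ is nilpotent.
\end{lemma}

\begin{proof}
The holomorphic degree gives a finite filtration of $\mathcal{A}^\bullet(X)$ whose graded pieces are shifted Dolbeault complexes. This proves the first assertion.

Outside $Z$, choose a smooth $(1,0)$-form $\eta$ such that $\eta(v)=1$. The form $\db_v\eta=\db\eta-1$ is invertible, and $1=\db_v(\eta/\db_v\eta)$. Thus the complex of sheaves $\mathcal{A}^\bullet$ is exact outside $Z$. Let $c$ be a nonzero complex number. The form $c-\alpha$ is invertible near $Z$, so multiplication by $c-\alpha$ is a quasi-isomorphism of $\mathcal{A}^\bullet$. As this is a bounded complex of fine sheaves, multiplication by $c-\alpha$ is bijective on $\mathrm{H}_v$. Therefore multiplication by $\alpha$ has no nonzero eigenvalue on $\mathrm{H}_v$.
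\end{proof}

Let $\nabla$ be the Chern connection of a hermitian metric on $\Omega^1_X$, which is not assumed to be invariant. Let $R$ be its curvature, and set
\[
\mu=L-\nabla_v,\qquad\Theta=R+\mu.
\]
Then $\mu$ is a smooth endomorphism of $\Omega^1_X$. If $\nabla=d+\theta$ in a holomorphic frame, we have $R=\db\theta$ and $\mu=A-\iota_v\theta$. Hence $\Theta=A+\db_v\theta$, and the entries of $\Theta$ are $\db_v$-closed.

We identify symmetric polynomials in $x=(x_1,\dots,x_n)$ with invariant polynomials on $n\times n$ matrices. The map $P\mapsto P(\Theta)$ induces an algebra morphism from symmetric polynomials to $\mathrm{H}_v$. The numbers
\[
I(P)=\Bigl(\frac{i}{2\pi}\Bigr)^n\int_XP(\Theta)
\]
are, up to normalization, the invariants of Futaki and Morita \cite{FM}. They vanish if $\deg P<n$.

\begin{proposition}\label{finite}
There are differential operators $(A_\lambda)_{\lambda\in\Sigma}$ with constant coefficients on $\C^n$ such that, for every symmetric polynomial $P$,
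\[
I(P)=\sum_{\lambda\in\Sigma}(A_\lambda P)(\lambda).
\]
\end{proposition}

\begin{proof}
Let $\mathfrak{a}$ be the ideal of symmetric polynomials vanishing on $\Sigma$. For $P$ in $\mathfrak{a}$, the $(0,0)$-component $P(\mu)$ of $P(\Theta)$ vanishes on $Z$. Since $\mathfrak{a}$ is finitely generated, Lemma \ref{nilpotent} shows that $I$ vanishes on some power $\mathfrak{a}^k$.

Extend $I$ to $\C[x]$ by composing it with the average over the symmetric group. This average is linear over symmetric polynomials, so the extension vanishes on the ideal $\mathfrak{a}^k\,\C[x]$. Symmetric polynomials separate the orbits of the symmetric group, so the zero set of this ideal is $\Sigma$. By the Nullstellensatz, $I(P)$ depends only on a jet of fixed finite order of $P$ at the points of $\Sigma$.
\end{proof}

\section{Characters of holomorphic flows}\label{char}

From now on we also fix an integer $N\geq1$ and a holomorphic line bundle $M$ with an isomorphism $M^N\simeq K_X$. The choice $N=1$ is always possible. Since $\C$ is simply connected, the action of the flow on $K_X$ lifts to $M$.

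\begin{definition}
A natural bundle is a bundle $V=\rho(\Omega^1_X)\otimes M^j$, where $\rho$ is a rational representation of $\mathrm{GL}_n(\C)$ and $j$ is an integer. We put
\[
\ch_V(x)=e^{j(x_1+\dots+x_n)/N}\,\tr\rho\bigl(\mathrm{diag}(e^{x_1},\dots,e^{x_n})\bigr),\qquad
\Phi_V(x)=\ch_V(x)\prod_{a=1}^n\frac{x_a}{e^{x_a}-1}.
\]
\end{definition}

All the formulas below are linear in $V$, and we use them for complex linear combinations of natural bundles. The product of $e^{j(x_1+\dots+x_n)/N}$ with any symmetric Laurent polynomial in the $e^{x_a}$ is equal to $\ch_V$ for such a combination.

The automorphism $(t,z)\mapsto(t,\phi_t(z))$ of $\C\times X$ acts on the direct images $\oo_\C\otimes \mathrm{H}^k(X,V)$. Hence the action of $\phi_t^*$ on $\mathrm{H}^k(X,V)$ is holomorphic in $t$, and it can be written $\exp(tL_k)$. In particular,
\begin{equation}\label{weights}
\chi(\phi_t,V)=\sum_{w\in\C}n_w(V)\,e^{wt},
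\end{equation}
where the $n_w(V)$ are constants, almost all zero.

\medskip

We compute this function with the Riemann-Roch theorem of O'Brian, Toledo and Tong \cite{OTT}, in the following form. If $\pi\colon\xx\to B$ is a holomorphic submersion between compact complex manifolds and $\vv$ is a holomorphic vector bundle on $\xx$, then
\begin{equation}\label{grr}
\sum_k(-1)^k\ch(\mathrm{R}^k\pi_*\vv)=\pi_*\bigl(\ch(\vv)\td(\mathrm{T}_{\xx/B})\bigr)\quad\text{in }\bigoplus_r\mathrm{H}^r(B,\Omega^r_B).
\end{equation}
Here a characteristic class of degree $r$ of a vector bundle is represented by the $(r,r)$-component of the Chern-Weil form of any connection compatible with the holomorphic structure, and $\pi_*$ is integration along the fibers. Formula \eqref{grr} is applied over an auxiliary base in \cite{G} to control the variation of determinant bundles. The base needed here is provided by the next lemma.

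\begin{lemma}\label{base}
For every $r\geq0$, there is a compact complex manifold $B$ with a $\db$-closed $(0,1)$-form $\xi$ such that the form $\omega=d\xi$ satisfies $[\omega]^r\neq0$ in $\mathrm{H}^r(B,\Omega^r_B)$.
\end{lemma}

\begin{proof}
Let $S$ be the compact quotient of $\C^3$ by the group of transformations
\[
(z_1,z_2,z_3)\longmapsto(z_1+a,\ z_2+b,\ z_3+\bar bz_1+c),\qquad a,b,c\in\Z[i].
\]
The form $\varphi=dz_3-\bar z_2\,dz_1$ descends to $S$, and $d\varphi=dz_1\wedge d\bar z_2$. Hence $\bar\varphi$ and $\beta=dz_1\wedge d\bar z_2\wedge\varphi\wedge\bar\varphi$ are $\db$-closed, and $d\bar\varphi\wedge\beta$ has nonzero integral.

Take $B=S^r$, and let $\xi$ be the sum of the $r$ pullbacks of $\bar\varphi$. The product of $\omega^r$ with the $r$ pullbacks of $\beta$ has integral $r!\,(\int_Sd\bar\varphi\wedge\beta)^r\neq0$. By Stokes' formula, $\omega^r$ is not $\db$-exact.
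\end{proof}

For a Killing field, the following statement is the Kirillov formula of Berline and Vergne \cite{BV}. Related formulas are given in \cite{O} for isolated zeros and in \cite{EF} for traces of differential operators. We give a proof because no invariant metric is available.

\begin{proposition}\label{kirillov}
Let $\Phi_{V,l}$ be the homogeneous part of degree $l$ of the Taylor series of $\Phi_V$. Then
\[
\chi(\phi_t,V)=\sum_{r\geq0}t^r\,I(\Phi_{V,n+r}).
\]
\end{proposition}

\begin{proof}
Fix $r$, and take $B$, $\xi$ and $\omega$ as in Lemma \ref{base}. Cover $B$ by open sets $U_\alpha$ on which $\xi=\db h_\alpha$. The differences $h_\alpha-h_\beta$ are holomorphic, so there is a complex structure on the smooth manifold $B\times X$ for which the maps
\[
(b,z)\longmapsto\bigl(b,\phi_{-h_\alpha(b)}(z)\bigr)
\]
are biholomorphisms onto the complex products $U_\alpha\times X$. Let $\xx$ be the resulting complex manifold. The first projection $\pi\colon\xx\to B$ is a holomorphic fiber bundle. The $(0,1)$-vectors of $\xx$ are spanned by those of $X$ and by the vectors $u+\xi(u)v$, where $u$ is a $(0,1)$-vector of $B$.

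In the same way, the pullback of $V$ to $B\times X$ becomes a holomorphic bundle $\vv$ on $\xx$. Its local holomorphic sections are the families $s_b=\phi_{-h_\alpha(b)}^*\sigma_b$, where $\sigma$ is holomorphic for the product structure. The bundle obtained from $\Omega^1_X$ is $\Omega^1_{\xx/B}$, and the one obtained from $M$ is an $N$-th root of its determinant. Therefore
\begin{equation}\label{integrand}
\ch(\vv)\td(\mathrm{T}_{\xx/B})=\Phi_V(\Omega^1_{\xx/B}),
\end{equation}
where a symmetric series is evaluated on the Chern roots.

\smallskip

We first compute the left-hand side of \eqref{grr}. The sheaf $\mathrm{R}^k\pi_*\vv$ is locally free. Its underlying smooth bundle is $B\times \mathrm{H}^k(X,V)$, and its holomorphic sections are the maps $\exp(-h_\alpha L_k)\,\sigma$ with $\sigma$ holomorphic. The connection $d+\xi L_k$ is compatible with this structure and has curvature $\omega L_k$. So the component of degree $r$ of the left-hand side is
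\begin{equation}\label{left}
\Bigl[\frac{i\omega}{2\pi}\Bigr]^r\,\frac{1}{r!}\sum_k(-1)^k\tr(L_k^r).
\end{equation}

We now turn to the right-hand side. A holomorphic section $s$ of $\Omega^1_{\xx/B}$ is holomorphic along the fibers and satisfies $\db_Bs+\xi\,Ls=0$. Since $L=\nabla_v+\mu$, the connection $\nabla+\xi\mu$ annihilates $s$ in all $(0,1)$-directions, so it is compatible with the holomorphic structure. Its curvature is
\[
F=R+\omega\mu-\xi\wedge\nabla\mu.
\]
Let $P$ be a homogeneous symmetric polynomial of degree $n+r$. As $\xi\wedge\xi=0$, the terms of $P(F)$ that contain $\xi$ have odd degree along $X$, and their fiber integral is zero. Among the other terms, only those of degree $n$ in $R$ contribute. Hence
\[
\pi_*P(F)=\omega^r\int_XP(\Theta).
\]
Since $\pi$ is holomorphic, $\pi_*$ has bidegree $(-n,-n)$, so the same equality holds for the $(n+r,n+r)$-component of $P(F)$. By \eqref{integrand}, the component of degree $r$ of the right-hand side of \eqref{grr} is $[i\omega/2\pi]^r\,I(\Phi_{V,n+r})$. Comparing with \eqref{left} and using $[\omega]^r\neq0$, we obtain the $r$-th Taylor coefficient of $\chi(\phi_t,V)$.
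\end{proof}

We can now state the fixed point formula. For $\lambda$ in $\Sigma$, put
\[
\Psi_{V,\lambda}(x)=\ch_V(x)\prod_{\lambda_a=0}\frac{x_a}{e^{x_a}-1}\ \prod_{\lambda_a\neq0}\frac{1}{e^{x_a}-1}.
\]
Let $\Lambda$ be the subgroup of $\C$ generated by the numbers $\lambda_a/N$, for $\lambda$ in $\Sigma$ and $1\leq a\leq n$. It is free of finite rank.

\begin{definition}
A morphism $m\colon\Lambda\to\Z$ is admissible if $m(\lambda_a)\neq0$ whenever $\lambda\in\Sigma$ and $\lambda_a\neq0$. We write $m(\lambda)=(m(\lambda_1),\dots,m(\lambda_n))$. This vector belongs to $(N\Z)^n$.
\end{definition}

\begin{proposition}\label{fixed}
There are differential operators $(D_\lambda)_{\lambda\in\Sigma}$ with constant coefficients, $D_\lambda$ being homogeneous of order $d(\lambda)$, such that the following holds for every natural bundle $V$.

\emph{(i)} The coefficient $n_w(V)$ is zero unless $w\in\Lambda$, and
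\[
\chi(\phi_t,V)=\sum_{\lambda\in\Sigma}(D_\lambda\Psi_{V,\lambda})(t\lambda).
\]

\emph{(ii)} If $m$ is admissible, the function $\chi_m(s,V)=\sum_{w}n_w(V)\,e^{m(w)s}$ satisfies
\[
\chi_m(s,V)=\sum_{\lambda\in\Sigma}(D_\lambda\Psi_{V,\lambda})\bigl(s\,m(\lambda)\bigr).
\]

\emph{(iii)} If $\chi_m(s,V)$ is independent of $s$ for every admissible $m$, then $\chi(\phi_t,V)$ is independent of $t$.
\end{proposition}

The equalities are between meromorphic functions on $\C$. For a circle action, the role of $D_\lambda$ is played by integration over the fixed components with weights $\lambda$, which have dimension $d(\lambda)$.

\begin{proof}
(i) The function $\Phi_V$ is holomorphic near the origin, and $I$ vanishes in degrees less than $n$. Propositions \ref{finite} and \ref{kirillov} thus give, for small nonzero $t$,
\[
\chi(\phi_t,V)=t^{-n}\sum_{\lambda\in\Sigma}A_\lambda\bigl(\Phi_V(tx)\bigr)\big|_{x=\lambda}.
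\]
Let $Q_\lambda$ be the product of the variables $x_a$ such that $\lambda_a\neq0$. Then
\[
\Phi_V(tx)=t^{n-d(\lambda)}\,Q_\lambda(x)\,\Psi_{V,\lambda}(tx).
\]
By the Leibniz rule, there is an operator $A'_\lambda$ with constant coefficients such that $A_\lambda(Q_\lambda G)(\lambda)=(A'_\lambda G)(\lambda)$ for every holomorphic germ $G$ at $\lambda$. If $A'_{\lambda,k}$ is its homogeneous part of order $k$, we get
\begin{equation}\label{powers}
\chi(\phi_t,V)=\sum_{\lambda\in\Sigma}\sum_{k\geq0}t^{k-d(\lambda)}\,(A'_{\lambda,k}\Psi_{V,\lambda})(t\lambda).
\end{equation}

The functions $t^ke^{wt}$, for $k$ in $\Z$ and $w$ in $\C$, are linearly independent. In particular, we can identify the group algebra $\C[\Lambda]$ with the span of the $e^{wt}$, $w\in\Lambda$. Let $\mathcal{S}$ be the ring obtained from it by inverting the elements $e^{\lambda_at}-1$ such that $\lambda_a\neq0$.

The function $\Psi_{V,\lambda}$ is a linear combination of products of functions of one variable. If $\lambda_a=0$, the factor in $x_a$ is holomorphic at $0$, and its derivatives at $t\lambda_a=0$ are constants. If $\lambda_a\neq0$, this factor and its derivatives are polynomials in $e^{\pm x_a/N}$ and $(e^{x_a}-1)^{-1}$. Hence every derivative of $\Psi_{V,\lambda}$, evaluated at $t\lambda$, belongs to $\mathcal{S}$.

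Multiply \eqref{powers} by a nonzero common denominator $\Delta$ in $\C[\Lambda]$. By \eqref{weights}, the left-hand side is a combination of exponentials with constant coefficients. By linear independence, the terms of the right-hand side with $k\neq d(\lambda)$ have sum zero. This gives the formula with $D_\lambda=A'_{\lambda,d(\lambda)}$, and shows that $\Delta\,\chi(\phi_t,V)$ lies in $\C[\Lambda]$. Multiplication by $\Delta$ is injective, and it preserves the decomposition of exponential sums according to the cosets of $\Lambda$ in $\C$. So $\chi(\phi_t,V)$ lies in $\C[\Lambda]$.

\smallskip

(ii) Since $m$ is admissible, the substitution $e^{wt}\mapsto e^{m(w)s}$ extends to an algebra morphism from $\mathcal{S}$ to the meromorphic functions of $s$. By the description of the derivatives given above, it sends $(D_\lambda\Psi_{V,\lambda})(t\lambda)$ to $(D_\lambda\Psi_{V,\lambda})(s\,m(\lambda))$. It remains to apply it to (i).

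\smallskip

(iii) Given finitely many nonzero elements of $\Lambda$, there is a morphism from $\Lambda$ to $\Z$ that vanishes on none of them. So we can choose an admissible $m$ that is injective on $\{0\}\cup\{w:n_w(V)\neq0\}$. The constancy of $\chi_m(s,V)$ then forces $n_w(V)=0$ for $w\neq0$.
\end{proof}

\section{Proof of the theorems}\label{pf}

By \cite{BM}, $\Aut^0(X)$ is a complex Lie group acting holomorphically on $X$, whose Lie algebra consists of the holomorphic vector fields. If $V$ is a tensor bundle, the argument preceding \eqref{weights} shows that $g\mapsto\chi(g,V)$ is holomorphic on this group. It is therefore constant as soon as it is constant along every flow. For Theorems \ref{main} and \ref{elliptic}, Proposition \ref{fixed} (iii) allows us to fix $v$ and an admissible morphism $m$, and to prove only that $\chi_m(s,V)$ is constant.

\begin{proof}[Proof of Theorem \ref{main}]
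Take $N=1$ and $V=\sum_py^p\,\Omega^p_X$, where $y$ is any complex number. Then
\[
\Psi_{V,\lambda}(x)=\prod_{\lambda_a=0}\frac{x_a(1+ye^{x_a})}{e^{x_a}-1}\ \prod_{\lambda_a\neq0}\frac{1+ye^{x_a}}{e^{x_a}-1}.
\]
The function $(1+ye^x)/(e^x-1)$ and each of its derivatives are bounded for $x$ real and $|x|\geq1$. By Proposition \ref{fixed} (ii), $\chi_m(s,V)$ stays bounded as $s\to\pm\infty$. Being a Laurent polynomial in $e^s$, it is constant. Since $y$ is arbitrary, each $\chi_m(s,\Omega^p_X)$ is constant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{elliptic}]
We apply Liu's modularity argument \cite{Li2} to Proposition \ref{fixed} (ii).

First, $K_X$ has a holomorphic $N$-th root $M$. Indeed, write $\mathrm{c}_1(K_X)=N\delta$. The image of $\delta$ in the vector space $\mathrm{H}^2(X,\oo_X)$ is torsion, hence zero, so $\delta=\mathrm{c}_1(M_0)$ for some holomorphic line bundle $M_0$. Then $K_X\otimes M_0^{-N}$ lies in the image of $\mathrm{H}^1(X,\oo_X)$, which is a divisible group.

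\smallskip

Let $\Gamma$ be a lattice in $\C$ and let $\psi$ be a nontrivial character of $\Gamma$ such that $\psi^N=1$. There is a unique meromorphic function $f=f_{\Gamma,\psi}$ that is holomorphic outside $\Gamma$, has a simple pole of residue one at $0$, and satisfies $f(x+\gamma)=\psi(\gamma)f(x)$ for $\gamma$ in $\Gamma$. Uniqueness follows from Liouville's theorem. For existence, we can rescale and assume that
\begin{equation}\label{normal}
\Gamma=2\pi i(\Z+\Z\tau),\qquad\psi(2\pi i)=e^{2\pi ij/N},\qquad\psi(2\pi i\tau)=\zeta^{-1},
\end{equation}
where $\operatorname{Im}\tau>0$, $0\leq j<N$, $\zeta^N=1$ and $(j,\zeta)\neq(0,1)$. Put $\kappa=e^{2\pi i\tau/N}$ and $q=\kappa^N$. The product $\vartheta(u)=\prod_{k\geq1}(1-q^{k-1}u)(1-q^k/u)$ has simple zeros at the powers of $q$ and no other zeros, and $\vartheta(qu)=-\vartheta(u)/u$. It follows that $f(x)=C\,h(x,\kappa)/(e^x-1)$, where $C\neq0$ does not depend on $x$ and
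\[
h(x,\kappa)=\frac{e^{jx/N}\,\vartheta(\zeta\kappa^je^x)}{\prod_{k\geq1}(1-q^ke^x)(1-q^ke^{-x})}.
\]

For any pair $(\Gamma,\psi)$, define
\[
G_\lambda(x)=\prod_{\lambda_a=0}x_af(x_a)\prod_{\lambda_a\neq0}f(x_a),\qquad
F_{\Gamma,\psi}(s)=\sum_{\lambda\in\Sigma}(D_\lambda G_\lambda)\bigl(s\,m(\lambda)\bigr).
\]
The function $F_{\Gamma,\psi}$ is meromorphic, with poles contained in $\Q\Gamma$. It is $\Gamma$-periodic, because the integers $m(\lambda_a)$ are multiples of $N$. For $c$ in $\C^*$, transport $\psi$ to $c\Gamma$. Then $f_{c\Gamma,\psi}(cx)=c^{-1}f_{\Gamma,\psi}(x)$. Since $D_\lambda$ is homogeneous of order $d(\lambda)$, we obtain
\begin{equation}\label{scale}
F_{c\Gamma,\psi}(cs)=c^{-n}F_{\Gamma,\psi}(s).
\end{equation}

We claim that in the situation \eqref{normal}, $F_{\Gamma,\psi}$ has no pole on $i\R$. The function $h$ is holomorphic on the domain $|\kappa|^Ne^{|\operatorname{Re}x|}<1$. Expanding in powers of $\kappa$ gives
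\[
\prod_{a=1}^nh(x_a,\kappa)=\sum_{l\geq0}\kappa^l\ch_{V_l}(x),
\]
where each $V_l$ is a linear combination of natural bundles $\rho(\Omega^1_X)\otimes M^j$. For our value of $\kappa$, this series and its derivatives in $x$ converge locally uniformly when all the $|\operatorname{Re}x_a|$ are small enough. Let $\Pi$ be the discrete subset of $i\R$ where $e^{s\,m(\lambda_a)}=1$ for some nonzero $\lambda_a$. By Proposition \ref{fixed} (ii),
\begin{equation}\label{series}
F_{\Gamma,\psi}(s)=C^n\sum_{l\geq0}\kappa^l\,\chi_m(s,V_l),
\end{equation}
locally uniformly on the complement of $\Pi$ in a strip around $i\R$. The terms of this series are entire functions of $s$. By the maximum principle, the series also converges uniformly near each point of $\Pi$, and the claim follows.

Now let $(\Gamma,\psi)$ be arbitrary and let $s_0$ be in $\Q\Gamma$. Choose a primitive vector $\gamma$ of $\Gamma$ such that $s_0\in\Q\gamma$, and put $c=2\pi i/\gamma$. Then $(c\Gamma,\psi)$ has the form \eqref{normal} and $cs_0$ lies in $i\R$. By the claim and \eqref{scale}, $s_0$ is not a pole of $F_{\Gamma,\psi}$. This elliptic function is therefore constant.

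\smallskip

Finally, take $j=0$ and $\zeta=y$ in \eqref{normal}. Then the series in \eqref{series} is $\sum_lq^l\chi_m(s,\eee_l(y))$. For $0<|q|<1$, its sum does not depend on the point $s$ of $i\R\setminus\Pi$. Hence each coefficient $\chi_m(s,\eee_l(y))$ is constant.

If $\mathrm{c}_1(X)$ is a torsion class, it is divisible by every integer prime to its order. For $g$ in $\Aut^0(X)$, the Laurent polynomial $\chi(g,\eee_l(y))-\chi(\mathrm{id},\eee_l(y))$ in $y$ then vanishes at infinitely many roots of unity, so it is zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{vanishing}]
(i) The hypothesis means that every $\lambda$ in $\Sigma$ has a nonzero coordinate. For $0<j<N$, the function $e^{jx/N}/(e^x-1)$ and its derivatives tend to zero as $x\to\pm\infty$. Let $m$ be admissible. By Proposition \ref{fixed} (ii), $\chi_m(s,M^j)$ tends to zero as $s\to\pm\infty$, so this Laurent polynomial in $e^s$ vanishes identically. Its value at $s=0$ is $\chi(X,M^j)$.

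\smallskip

(ii) We perform a Kummer construction on the non-K\"ahler torus fibrations of Blanchard and Sommese (see \cite{S}). Let $E$ be an elliptic curve, let $\iota=-\mathrm{id}_E$, and let $\wp\colon E\to\mathbb{P}^1$ be the quotient by $\iota$. Fix $d\geq1$ and put $H=\wp^*\oo(d)$. The involution $\iota$ has a canonical lift to $H$, which is the identity on the fibers over the four fixed points. The space $\mathrm{H}^0(E,H)$ has dimension $2d$ and its invariant part has dimension $d+1$, so its anti-invariant part has dimension $d-1$.

Choose invariant sections $s_0$, $s_1$ of $H$ without common zero. The sections
\[
(\alpha s_0+\bar\beta s_1,\ \beta s_0-\bar\alpha s_1),\qquad(\alpha,\beta)\in\Z[i]^2,
\]
form a lattice in every fiber of $H\oplus H$. Indeed, the matrix applied to $(s_0,s_1)$ has determinant $-|\alpha|^2-|\beta|^2$, which is nonzero for every nonzero $(\alpha,\beta)$ in $\C^2$. The quotient $Y$ of $H\oplus H$ by this lattice is a compact threefold fibered over $E$. Put $W=Y\times E$, and keep the letter $H$ for the pullbacks of $H$ through $Y$. Then $K_W\simeq H^{-2}$.

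Let $\sigma$ be the involution of $W$ given by $-\iota$ on $H\oplus H$ and by $\iota$ on the second factor. It has $4\cdot16\cdot4=256$ fixed points, and its differential at each of them is $-\mathrm{id}$. Let $\widetilde W$ be the blow-up of these points, with exceptional divisor $D$. The fixed locus of $\sigma$ on $\widetilde W$ is $D$, so $X=\widetilde W/\sigma$ is a smooth fourfold. The anti-invariant sections of $H\oplus H$ act on $W$ by fiberwise translations that commute with $\sigma$. These translations lift to $\widetilde W$ and descend to $X$. Hence $\dim\Aut(X)\geq2d-2$.

Let $\nu\colon\widetilde W\to X$ be the quotient map. We have $K_{\widetilde W}\simeq H^{-2}(3D)\simeq\nu^*K_X(D)$, so $\nu^*K_X$ is the square of $H^{-1}(D)$. The canonical lift of $\sigma$ to $H^{-1}(D)$ acts by $-1$ on the fibers over $D$. With the opposite lift, this bundle descends to a line bundle $M$ on $X$. Two involutions of $\nu^*K_X$ lifting $\sigma$ differ by a sign, so they agree if both are trivial over $D$. Therefore $M^2\simeq K_X$. Thus $X$ is spin, and $\hat A(X)=\chi(X,M)$ by the Riemann-Roch theorem.

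The cohomology of $M$ is the anti-invariant part of the cohomology of $H^{-1}(D)$, for the canonical lift. The restriction of $H^{-1}(D)$ to each component of $D$ is $\oo_{\mathbb{P}^3}(-1)$, which has no cohomology. So we have equivariant isomorphisms
\[
\mathrm{H}^k(\widetilde W,H^{-1}(D))\simeq \mathrm{H}^k(\widetilde W,H^{-1})\simeq \mathrm{H}^k(W,H^{-1}).
\]
The K\"unneth formula and $\chi(E,\oo_E)=0$ give $\chi(W,H^{-1})=0$. By the Atiyah-Bott formula \cite{AB}, each fixed point contributes $1/\det(2\,\mathrm{id})=1/16$ to $\chi(\sigma,H^{-1})$. We conclude that
\[
\hat A(X)=\frac12\bigl(\chi(W,H^{-1})-\chi(\sigma,H^{-1})\bigr)=\frac12\Bigl(0-\frac{256}{16}\Bigr)=-8.\qedhere
\]
\end{proof}

\end{document}
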